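# The instanton singularity of renormalised $\phi^3$ theory in six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The renormalised perturbation series of massive $\phi^3$ theory in six dimensions diverges factorially and is not Borel summable at real coupling. More precisely, take the $\beta$-function, or any one particle irreducible Green function with at least four legs at any Euclidean momenta. Its Borel transform continues along the positive axis up to the action of the instanton and is singular there, as predicted by Lipatov's method.

## 1 Introduction

Connes and Kreimer [CK] encode the renormalisation of $\phi^3$ theory in six dimensions in a Hopf algebra of graphs. Van der Laan [La] identifies its characters with formal series of graphs, composed by insertion. Summing over graphs gives a power series in the coupling $g$, and the algebra does not tell whether this series defines a function. Dyson [Dy] argued that such series diverge. Lipatov [Li] predicted a singularity of the Borel transform at the action of a classical solution, the instanton (see [HRW], [Mc] for cubic interactions). In six dimensions this action is $T/\lambda$, where
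$$\lambda=g^2/(4\pi)^3,\qquad T=12/5 .$$
This paper proves that the singularity exists and that it is the first one on the positive axis.

Divergence was proved by Jaffe [Ja] in two dimensions and by de Calan–Rivasseau [CR2] for $\phi^4_3$. There the coupling needs no renormalisation. When it does, counterterms of both signs grow factorially and might cancel the growth of the number of graphs. The rigorous results I know for this case are upper bounds, mainly for $\phi^4_4$ (de Calan–Rivasseau [CR1], Magnen–Nicolò–Rivasseau–Sénéor [MNRS], David–Feldman–Rivasseau [DFR], Kopper [Ko]; compare Kreimer–Yeats [KY]). We avoid the cancellations by expanding the Borel transform at a point just below $T$ instead of at $0$. At that point large graphs contribute with one sign.

Section 3 determines the growth of the sum of graphs without subdivergences. It uses the scale decomposition of [FMRS] and the Gaussian moments of Spencer [Sp]. The upper bound is an analogue of that in [MNRS].

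Section 4 continues the Borel transforms along $[0,T)$. It closes the Callan–Symanzik equations by the skeleton expansion, an idea of Callan [Ca] that is related to 't Hooft's treatment of planar graphs [tH].

Section 5 proves the positivity of large graphs and bounds the remaining terms, in the spirit of Pringsheim's theorem and of Bender [Be]. Section 6 deduces the main results, Theorems 6.1 and 6.2.

## 2 Preliminaries

The letters $C,c$ denote positive constants. The Borel transform of $f=\sum f_j\lambda^j$ is $\hat f(t)=\sum_{j\ge1}f_jt^{j-1}/(j-1)!$. It turns products of series without constant term into convolutions, and $\lambda^2\partial_\lambda$ into multiplication by $t$.

The *tube* is the set of $(p_1,\dots,p_n)\in(\mathbb C^6)^n$ with $\sum p_i=0$ and $\sum\|\mathrm{Im}\,p_i\|_1<1$. A single momentum $p$ stands for $(p,-p)$. Put $L(p)=\log\max(1,|p_1|,\dots,|p_n|)$ and $D=\sum p_i\cdot\partial_{p_i}$.

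### Graphs

Graphs are trivalent, with numbered legs. They are 1PI if they are connected and have no bridge. For a subgraph $A$, let $d(A)$ count the half-edges at its vertices that are not part of its edges. If $A$ is connected, with $h$ loops and $E$ edges, then $6h-2E=6-2d(A)$.

A *skeleton* is a 1PI graph with $n\ge4$ legs in which every connected subgraph with an edge has $d\ge4$. With $h$ loops it has $k=2h+n-2$ vertices and $E=3h+n-3$ edges. Every 1PI graph with at least four legs arises from a unique skeleton by inserting graphs with two or three legs. In the language of [La], skeletons freely generate a right module over the operad of divergent graphs.

For $p$ in the tube, route $p$ along a fixed spanning tree of each skeleton and add real loop momenta $l_i$. This gives momenta $q_e$ on the edges and triples $q_\nu$ at the vertices, all in the tube. Put $x_e=L(q_e)$ and $\Lambda=\max_e x_e$. Then $L(p),L(q_\nu)\le\Lambda+1$. Summing over skeletons with $n$ legs and $h$ loops, define
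$$\int f\,d\mu^p_{n,h}=\sum_G\frac1{|\mathrm{Aut}\,G|}\int f\prod_e\frac1{1+q_e^2}\prod_{i=1}^h\frac{d^6l_i}{\pi^3}.$$
For real $p$, Schwinger parameters give
$$\int f\,d\mu^p_{n,h}=\sum_G\frac1{|\mathrm{Aut}\,G|}\int\frac{d\alpha}{U_G(\alpha)^3}\,e^{-\sum\alpha_e(1+|I_e|^2)}\;\mathbb E f(\xi+I).\tag{1}$$
Here $U_G$ is the first Symanzik polynomial. The flow $I$ is the electrical current with sources $p$ and resistances $\alpha$, so $|I_e|\le C|p|$. Each $\xi_e$ is a centred isotropic Gaussian vector in $\mathbb R^6$, with a standard deviation $\varsigma_e(\alpha)>0$ homogeneous of degree $-\frac12$.

### Green functions

The Lagrangian is $\frac12(\partial\phi)^2+\frac12\phi^2-\frac g6\phi^3$. Its renormalised 1PI functions $\Gamma^{(n)}$ are normalised at zero momentum. Write
$$\Gamma^{(2)}=1+p^2-\Sigma,\qquad \Gamma^{(3)}=-gV,\qquad \Gamma^{(n)}=-g^{n-2}W_n\quad(n\ge4),$$
with $V=1+v$, $v(0)=0$ and $\Sigma=O(|p|^4)$. Put
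$$\Pi=\Sigma/(1+p^2),\qquad P=(1-\Pi)^{-1},\qquad S(p_1,p_2,p_3)=W_4(p_1,p_2,p_3,0).$$
For a function $f$ of three momenta, $f'$ is the coefficient of $p^2$ in $f(p,-p,0)$. Let $S^\circ=S-S(0)$ and $v^\bullet(p)=v(p,-p,0)-v'p^2$.

We use two classical identities of formal power series (see [Ca], [ZJ]). The first is the *skeleton expansion*
$$W_n(p)=\sum_{h\ge1}\int F\,d\mu^p_{n,h},\qquad F=\lambda^h\prod_\nu V(q_\nu)\prod_eP(q_e).\tag2$$
The second is the *Callan–Symanzik equation*. In a cubic theory a mass insertion is a leg of momentum zero, so for $n\ge2$ it reads
$$\big(6-2n-D+\beta\partial_g-\tfrac n2\eta\big)\Gamma^{(n)}(p)=-g^{-1}(2-\eta)\,\Gamma^{(n+1)}(p,0).$$
Write $\beta\partial_g=-B\partial_\lambda$. The cases $n=3$ and $n=2$ become
$$(D+B\partial_\lambda+\gamma)v=(2-\eta)S^\circ,\qquad (D+B\partial_\lambda+\eta-2)\Sigma=(2-\eta)v^\bullet,\tag3$$
$$\gamma=(2-\eta)S(0),\qquad B=\lambda(2\gamma-3\eta),\tag4$$
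$$\eta=-(2-\eta)v'.\tag5$$
The three box graphs give $S=\lambda S_1+\cdots$ with $S_1(0)=\frac12$ and $S_1'=-\frac1{12}$. Hence the leading terms of $v',\eta,\gamma,B$ are $-\frac\lambda{12},\ \frac\lambda6,\ \lambda,\ \frac32\lambda^2$.

## 3 The sum over skeletons

Let $\sigma$ be the best constant in $\|f\|_3\le\sigma\|\nabla f\|_2$ on $\mathbb R^6$. By [Au], $\sigma^6=5/(1152\pi^3)$, so
$$96\pi^3\sigma^6=1/T.\tag6$$

**3.1 Proposition.** *For $n\ge4$ and $0\le a<2$, uniformly for $p$ in the tube,*
$$\int e^{a\Lambda}\,|d\mu^p_{n,h}|\le h!\,T^{-h}e^{o(h)}.$$

**Proof.** We have $|1+q_e^2|\ge\frac34+|\mathrm{Re}\,q_e|^2$ and $e^{a\Lambda}\le C\sum_e(\frac34+|\mathrm{Re}\,q_e|^2)^{a/2}$. Introduce Schwinger parameters, drop the currents, and integrate over the overall scale of $\alpha$. This converges because $n-3-a/2>0$. It remains to bound
$$\frac1{k!\,6^k}\sum_G\int_{(0,1]^E}\alpha_{\min}^{-a/2}\,U_G^{-3}\,d\alpha ,$$
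where $G$ now runs over the choices of legs and pairings among $3k$ labelled half-edges that give a skeleton.

*A rough bound.* Give an edge the index $i$ if $4^{-i-1}<\alpha_e\le4^{-i}$, and give legs the index $0$. Let $\mathcal D$ be the sum, over the vertices, of the largest minus the smallest index at the vertex. Bound $U_G$ below by its largest monomial. A choice of indices then contributes at most
$$C^k2^{a\,i_{\max}}\prod_{i\ge1}\prod_A2^{6-2d(A)},$$
where $A$ runs over the components of the set of edges of index $\ge i$.

Put $\delta=(2-a)/4$. For $d\ge4$ we have $2d-6-a\ge\delta d$, and $\sum_{i,A}d(A)\ge\mathcal D$. So the contribution is at most $C^k2^{-\delta\mathcal D}$. Exploring $G$ from a leg shows that the sum of $2^{-\delta\mathcal D/2}$ over all indices is at most $C^k$. The weighted number of graphs is at most $C^kh!$. We may therefore assume $\mathcal D\le C_0k$, for a large constant $C_0$.

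*Windows.* Take a large integer $l$, and put $M=2^l$ and $\tau=C_0/l$. Place index $i$ in window $\lfloor(i+o)/l\rfloor$, where $0\le o<l$. Define $\mathcal D'$ like $\mathcal D$, with windows in place of indices. Its average over $o$ is $\mathcal D/l$, so $\mathcal D'\le\tau k$ for some $o$. Sum over $o$ and rescale $\alpha$ by $4^{-o}$. At the cost of a constant depending on $l$, window $j$ becomes $M^{-2j-2}<\alpha\le M^{-2j}$. The highest occupied window satisfies $j_{\max}\le\mathcal D'\le\tau k$.

Let $G_j$ be obtained by deleting the edges in windows below $j$ and contracting those above $j$. Its vertices are connected subgraphs $A$ of $G$, with $d(A)\ge3$. We have $U_G\ge\prod_jU_{G_j}$. Rescaling each window to $(M^{-2},1]$ bounds the integral by
$$(4\pi)^{3h}\prod_{j=0}^{j_{\max}}\Big(M^a\,\mathcal A(G_j)\prod_{A\in\mathrm{vert}(G_j)}M^{6-2d(A)}\Big).\tag7$$
Here $\mathcal A$ is the position space amplitude, with one vertex fixed in each component, for the positive propagator $\int_{M^{-2}}^1(4\pi\alpha)^{-3}e^{-x^2/4\alpha}d\alpha$. An empty window contributes at most $M^{a-2}\le1$.

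*Pairings.* Periodise the propagator on a torus of side $R\ge1$ and integrate all non-isolated vertices over the torus. By positivity this increases $\mathcal A$. Let $\phi$ be the Gaussian field with the periodised covariance, and put $\|\phi\|=\max(\|\phi\|_3,M^{-2}\|\phi\|_\infty)$.

Suppose $A$ has valence $d_j$ in $G_j$. Then $M^{6-2d(A)}|\int\phi^{d_j}|\le\|\phi\|^{d_j}$ if $d_j\ge3$. For $d_j\in\{1,2\}$ the same holds with a factor $R^6$. In that case $A$ has a leg or a half-edge in a lower window, so this occurs at most $\mathcal D'+n$ times in all.

Let $m_j$ be the number of paired half-edges in window $j$. Sum over the pairings by Wick's theorem, starting with the lowest window. At each step the bound is independent of the higher pairings. The sum of (7) is thus at most
$$(4\pi)^{3h}R^{6(\tau k+n)}\prod_{j:\,m_j>0}M^2\,\mathbb E\|\phi\|^{m_j}.$$

Let $\sigma_1>\sigma$. An element $f$ of the Cameron–Martin unit ball has $\|f\|_2\le1$ and $\|\nabla f\|_2\le1$. Aubin's inequality [Au] on the torus reads $\|f\|_3^2\le(\sigma^2+\epsilon)\|\nabla f\|_2^2+C_\epsilon R^{-2}\|f\|_2^2$. Also $M^{-4}\|f\|_\infty^2\le M^{-4}\mathbb E\phi(0)^2$, which is at most $(128\pi^3)^{-1}+o(1)<\sigma^2$ as $R\to\infty$. Hence for a large $R$, independent of $M$, the supremum of $\|f\|$ is less than $\sigma_1$. Gaussian concentration [Bl] gives
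$$M^2\,\mathbb E\|\phi\|^{m_j}\le b_j^{m_j}\quad(m_j>0),\qquad b_j^3=\sigma_1^3(m_j/e)^{3/2}+C_{l,R},\quad b_j\ge1 .$$

*Assignments.* Fix the numbers $m_j$, and sum $\prod_jb_j^{m_j}$ over the assignments of half-edges to windows with $\mathcal D'\le\tau k$. The result is at most
$$\tau^{-\tau k}\Big(\sum_{j_1,j_2,j_3\le\tau k}\tau^{\max j_i-\min j_i}b_{j_1}b_{j_2}b_{j_3}\Big)^k\le\tau^{-\tau k}(1+C\tau)^k\Big(\sum_jb_j^3\Big)^k .$$
Moreover $\sum_j b_j^3\le\sigma_1^3(3k/e)^{3/2}+O(k)$. The number of sequences $(m_j)_{j\le\tau k}$ grows at an exponential rate that tends to $0$ with $\tau$. By Stirling's formula the total is at most $h!\,(96\pi^3\sigma_1^6)^he^{\epsilon(\tau)h+o(h)}$, where $\epsilon(\tau)\to0$ as $\tau\to0$. Let $l\to\infty$, then $\sigma_1\to\sigma$, and use (6). QED

**3.2 Proposition.** $\ \limsup_h\big(\int d\mu^0_{4,h}/h!\big)^{1/h}=1/T$.

**Proof.** Put $\mathcal Z(y)=\sum_hy^h\int d\mu^0_{4,h}$. For $\rho>0$ let $\mathcal R$ be the ring of series with $\limsup|f_h/h!|^{1/h}\le\rho$. It is closed under substitution into convergent power series, and its elements $\lambda+O(\lambda^2)$ form a group under composition [Be], [Bo]. Suppose $\mathcal Z\in\mathcal R$. We must show that $\rho\ge1/T$.

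Consider the unrenormalised theory with propagator $\mathcal C(q)=e^{-\alpha_0(1+q^2)}/(1+q^2)$. Its amplitudes are finite, positive, and largest at zero momenta. At zero momenta, let $m/g$ be its one-point function and $s$ its self-energy. Let $gu$ and $g^2w$ be its three- and four-point vertices. Tadpole insertions are allowed throughout. The Dyson–Schwinger equations and the skeleton expansion give, coefficientwise,
$$m\le\frac{m^2}2+\frac{C\lambda}{1-s},\qquad s\le m+\frac{C\lambda u}{(1-s)^2},\qquad u\le1+\frac{C\lambda(w+u^2)}{(1-s)^3},\qquad w\le\frac{u^2\mathcal Z(y)}{1-s},$$
with $y=\lambda u^2(1-s)^{-3}$.

Replacing the inequalities by equalities gives majorants. By the implicit function theorem these are convergent series in $\lambda$ and $\mathcal Z(y)$, and $\lambda=y\,\Psi(y,\mathcal Z(y))$ with $\Psi$ convergent and $\Psi(0,0)=1$. So $m,s,u\in\mathcal R$. The sum $f$ of connected vacuum graphs per unit volume satisfies
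$$2\lambda\partial_\lambda f=\tfrac g6\langle\phi^3\rangle\le C\Big(\frac{m^3}\lambda+\frac m{1-s}+\frac{\lambda u}{(1-s)^3}\Big).$$
Thus $f\in\mathcal R$. For a ball $Q$, the series $\mathbb E\exp(\frac g6\int_Q\phi^3)$ is majorised by $e^{|Q|f}$, and so lies in $\mathcal R$.

Take $\psi\ge0$ supported in $Q$ with $\|\psi\|_{3/2}=1$. Put $\sigma_0^2=\langle\psi,\mathcal C\psi\rangle$ and $\zeta=\langle\phi,\psi\rangle/\sigma_0$. Then
$$\mathbb E\Big(\int_Q\phi^3\,\Big|\,\zeta\Big)=c_3\zeta^3+c_1\zeta,\qquad c_1\ge0,\qquad c_3=\int_Q(\mathcal C\psi/\sigma_0)^3\ge\sigma_0^3,$$
the last by Hölder's inequality. By Jensen's inequality the coefficient of $\lambda^h$ in our series is at least $(4\pi)^{3h}(6h-1)!!\,\sigma_0^{6h}/(36^h(2h)!)$. Hence $\rho\ge96\pi^3\sigma_0^6$. By the dual form of the Sobolev inequality, $\sigma_0$ comes arbitrarily close to $\sigma$ if we concentrate a suitable $\psi$ and then let $\alpha_0\to0$. QED

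## 4 Continuation of the Borel transform

### Realisations

**4.1 Definition.** Fix $T'\in(2,T)$, a small $\epsilon>0$ with $T'e^\epsilon<T$, and $x_0\ge1$. Let
$$\Omega=\{|t|<\epsilon\}\cup\{|t|<T',\ |\arg t|<\epsilon\}.$$
Let $T_\theta\in\{\epsilon,T'\}$ be the length of the ray $\arg t=\theta$ in $\Omega$. For $y\ge0$ put
$$H_\theta(y)=\{z:\mathrm{Re}(e^{i\theta}z)>x_0+y/T_\theta\}.$$
Suppose $\hat f$ is holomorphic on $\Omega$. A *realisation* of $f$ on $H(y)$ is a uniformly bounded family of holomorphic functions $f_\theta$ on $H_\theta(y)$ such that
$$\frac1{2\pi i}\int e^{zt}z^{-2}f_\theta(z)\,dz=\widehat{\lambda^2f}(t)\qquad\text{for }t\in e^{i\theta}[0,T_\theta).$$
The integral is along a line parallel to the boundary. Thus $1/z$ realises $\lambda$. An estimate for $f$ *on $H(y)$* means an estimate for some realisation.

**4.2 Lemma.**

1. *For a bounded function $m(z)$, the series with $|f|\le m$ on $H(y)$ form a convex set, closed under coefficientwise limits. Hence bounds may be integrated over parameters, and Cauchy's estimates hold for holomorphic parameters.*
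2. *Realisations are compatible with sums, products, multiplication by $z$, the derivative $\partial_z=-\lambda^2\partial_\lambda$, convergent power series in terms $O(1/z)$, substitutions $z\mapsto z+u(z)$, and flows $\dot z=u(z)$. This holds wherever the result is holomorphic and bounded.*
3. *If $|f|\le|z|^{-2}$ on $H(y)$, then $|f|\le C_\epsilon e^{(1+\epsilon)y}|z|^{-2}$ on $H(0)$, with $C_\epsilon$ independent of $x_0$ and $y$.*

**Proof.** (1) A bound on the realisation bounds $\widehat{\lambda^2f}$ uniformly on $\Omega$. Apply the theorems of Vitali and Montel.

(2) The first four operations are the usual rules for the Laplace transform. On sufficiently small half-planes the others are uniform limits of these, by Taylor expansion or Picard iteration, so the argument for (1) applies. The line of integration can then be moved back.

(3) By rotation take $\theta=0$. Let $\chi$ be smooth, supported in $(-1,(1+\epsilon)T_\theta)$, and equal to $1$ on $[0,T_\theta]$. Multiply the inverse Laplace transform of $f_\theta$ by $\chi$. This gives the new realisation
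$$\frac1{2\pi i}\int f_\theta(w)\tilde\chi(z-w)\,dw,\qquad \tilde\chi(u)=\int\chi(s)e^{-us}ds,$$
where we take $\mathrm{Re}\,w=\mathrm{Re}\,z+y/T_\theta$. Now use $|\tilde\chi(z-w)|\le C_\epsilon e^{(1+\epsilon)y}(1+|z-w|)^{-4}$ and $|z|/|w|\le1+|z-w|$. QED

### Solving the Callan–Symanzik equations

Fix $n$. Let $K$ be large and put $x_0=K^3$. Until the end of the proof of Theorem 4.5, constants may depend on $\epsilon$ and $n$ but not on $K$. Consider any pair of series $(S,\eta)$, with $S$ holomorphic on the tube and $O(6)$-invariant at real momenta, such that
$$|S-S_1/z|\le Ke^{-L/2}|z|^{-2},\qquad|\eta-1/(6z)|\le K^2|z|^{-2}\qquad\text{on }H(0).\tag8$$
Note that $S_1=O(e^{-L/2})$, by Proposition 3.1 and $L\le\Lambda+1$. Define $\gamma,B$ by (4), and $v,\Sigma$ by (3) and their normalisations.

**4.3 Lemma.** *On $H(0)$ we have $v'=-1/(12z)+O(K|z|^{-2})$. On $H(L/8)$, with $\varrho=|z|^{-1}+K^2L|z|^{-2}$,*
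$$V=\Big(1+\frac{3L}{2z}\Big)^{-2/3}e^{O(\varrho)},\qquad P=\Big(1+\frac{3L}{2z}\Big)^{1/9}e^{O(\varrho)}.$$

**Proof.** Let $z_\ell$ be the flow of $\dot z=z^2B=\frac32+O(K^2/|z|)$. It maps $H(y+\ell/8)$ into $H(y)$. Indeed, for $|\theta|<\epsilon$ it moves inwards, and otherwise it moves by at most $2\ell\le\ell/(8\epsilon)$. On $H(\ell/8)$ we have $\ell\le8T_\theta|z|$, so $|z_\ell|\asymp|z|$. Therefore
$$a_\ell:=e^{-\int_0^\ell\gamma}=\Big(1+\frac{3\ell}{2z}\Big)^{-2/3}e^{O(K^2\ell/|z|^2)},\qquad c_\ell:=e^{-\int_0^\ell\eta}=\Big(1+\frac{3\ell}{2z}\Big)^{-1/9}e^{O(K^2\ell/|z|^2)},$$
with the integrals taken along the flow. The solutions of (3) are
$$v(p)=\int_0^\infty a_\ell\,\big[(2-\eta)S^\circ(e^{-\ell}p)\big]_{z_\ell}d\ell,\qquad \Sigma(p)=\int_0^\infty e^{2\ell}c_\ell\,\big[(2-\eta)v^\bullet(e^{-\ell}p)\big]_{z_\ell}d\ell .\tag9$$

First let $L(p)=0$. Then $\zeta p$ is in the tube for $|\zeta|\le\frac1{10}$. As $S^\circ$ vanishes to second order at $0$, Cauchy's estimate gains a factor $e^{-2\ell}$. So the first integrand, minus its term in $1/z$, is $O(e^{-2\ell}(K+\ell)|z|^{-2})$ on $H(\ell/8)$. Apply Lemma 4.2(3) and integrate. This gives $v=v_1/z+O(K|z|^{-2})$ on $H(0)$, and hence the claim on $v'$. As $v^\bullet$ vanishes to fourth order, the same argument gives $\Sigma=O(1/|z|)$.

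For $L>0$, equation (3) gives
$$V(p)=a_L\big[V(e^{-L}p)\big]_{z_L}+\int_0^La_\ell\big[(2-\eta)S(e^{-\ell}p)\big]_{z_\ell}d\ell=a_L+O(1/|z|),$$
by the decay of $S$. This proves the claim on $V$. In particular $v=O((1+L)/|z|)$.

In the second integral of (9), the part $\ell>L$ is $O(e^{2L}/|z|)$. For $\ell\le L$, the term $v$ in $v^\bullet$ also contributes $O(e^{2L}/|z|)$. Since $-(2-\eta)v'=\eta+O(K^2|z|^{-2})$, the other term contributes $p^2(1-c_L)+O(e^{2L}\varrho)$. As $|1+p^2|\asymp e^{2L}$, we get $1-\Pi=c_L+O(\varrho)$. QED

**4.4 Lemma.** *If $\epsilon$ is small and $K$ is large, then $|F|\le C|z|^{-h}e^{\Lambda/8}$ on $H(h+(\Lambda+1)/8)$.*

**Proof.** Here $|z|\ge h/T_\theta$ and $|z|\ge K^3$. So the errors in Lemma 4.3 add up to at most $C+C\Lambda/K$.

If $|\theta|\ge\epsilon$, the main terms give at most $e^{C_1k(\Lambda+1)/|z|}\le e^{C_1n\epsilon(\Lambda+1)}$, with $C_1$ absolute.

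If $|\theta|<\epsilon$, put $r(L)=\log|1+3L/(2z)|$. For $0\le L'\le L$ we have $r(L')\le r(L)+C_1\epsilon L/|z|$. Divide the factor of each edge equally between its two ends. A vertex then carries
$$-\tfrac23r(L(q_\nu))+\tfrac1{18}\sum_{e\ni\nu}r(x_e)\le C_1\epsilon(\Lambda+1)/|z|,$$
because $0\le x_e\le L(q_\nu)$. Sum over the vertices. QED

**4.5 Theorem.** *The Borel transforms of $B,\eta,v,\Sigma$ and $W_n$ converge near $0$. They continue holomorphically along $[0,T)$, for all momenta in the tube.*

**Proof.** Given $(S,\eta)$ satisfying (8), define a new $S$ by (2) and a new $\eta$ as $-2v'/(1-v')$. The new $\eta$ is $1/(6z)+O(K|z|^{-2})$.

On the half-planes of Lemma 4.4 we have $|z^2F|\le C(T'/h)^{h-2}e^{\Lambda/8}$ for $h\ge2$. For $h=1$, Lemma 4.3 gives $|z^2(F-1/z)|\le C(1+\Lambda)$. By Lemma 4.2(3), these quantities are at most
$$Ch^3\,\frac{(T'e^\epsilon)^h}{h!}\,e^{\Lambda/2}\qquad\text{on }H(0).$$
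Since $e^{\Lambda/2}\le Ce^{\Lambda-L/2}$, Proposition 3.1 shows that the new $S$ satisfies $|S-S_1/z|\le Ce^{-L/2}|z|^{-2}$. So (8) is preserved when $K$ is large.

Iterate, starting from $(\lambda S_1,\lambda/6)$. Suppose a pair agrees with the true series through order $j$. After one step $S$ agrees through order $j+1$ and $\eta$ through order $j$. After two steps both agree through order $j+1$. By Lemma 4.2(1) the true series satisfy (8), so Lemmas 4.3 and 4.4 apply to them. The estimate above treats $W_n$ as well. Finally, $T'<T$ was arbitrary. QED

**4.6 Corollary.** *On compact subsets of $\Omega$, the transforms $\hat S,\hat\eta,\hat\gamma,\hat B$ are bounded, and*
$$|\hat v|+|\hat\Pi|\le C(1+L)\exp\big(\tfrac L8\min(1,|t|/\epsilon)\big).\tag{10}$$
*For real $t\in[2,T')$,*
$$|\hat F(t)|\le Ch^2\,\frac{t^h}{h!}\,e^{\Lambda/4}.\tag{11}$$

**Proof.** The boundedness follows from (8). For (10), invert the Laplace transform for $\lambda v$ and $\lambda\Pi$, and apply Cauchy's estimate on a disc of radius $c/(1+L)$. For (11), integrate along $\mathrm{Re}\,z=x_0+h/t+(\Lambda+1)/(8T')$, after subtracting $1/z$ if $h=1$. QED

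## 5 Large graphs

Fix one domain $\Omega_0$ as in Section 4, and a sufficiently small disc $\Delta=\{|t-T|<\rho_0\}$. Let $t_1=T-r$, where $r>0$ is much smaller than $\rho_0$. Near $t_1$ we use Section 4 a second time, with $T'>t_1$.

Write $[f]_N$ for the $N$-th Taylor coefficient of a function $f$ at $t_1$. Call a sequence *negligible* if it is $O(\rho^{-N})$ for some $\rho>r$. Estimates in $N$ are meant for large $N$.

### Regular parts

**5.1 Definition.** Let $f_1,\dots,f_m$, with $m\ge2$, be series without constant term of the kind treated in Theorem 4.5. Put $g_i=\prod_{j\ne i}f_j$. At most one coordinate of a point $u$ of the standard simplex exceeds $\frac23$. So for $t$ near $t_1$,
$$\widehat{f_1\cdots f_m}(t)=t^{m-1}\!\!\int\limits_{\max u_i\le2/3}\!\!\prod_i\hat f_i(tu_i)\,du+\sum_i\Big(\int_{2t/3}^{t_1}+\int_{t_1}^t\Big)\hat g_i(t-s)\hat f_i(s)\,ds .$$
The *Volterra part* consists of the integrals $\int_{t_1}^t$ with $f_i\ne\lambda$. The rest is the *regular part*. Taking the path from $2t/3$ to $t_1$ through $2T/3$ shows that the regular part is holomorphic on all of $\Delta$.

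Expand $F$ in monomials in $\lambda$, $v(q_\nu)$ and $\Pi(q_e)$, counting powers of $\lambda$ as regular. This defines $F^{\rm reg}$, with
$$\hat F(t)=F^{\rm reg}(t)+\sum_f\int_{t_1}^t\widehat{\partial_fF}(t-s)\,\hat f(s)\,ds,\tag{12}$$
where $f$ runs over the $v(q_\nu)$ and $\Pi(q_e)$. Put $W_n^{\rm reg}=\sum_h\int F^{\rm reg}d\mu^p_{n,h}$, and define $S^{\rm reg}$ accordingly.

**5.2 Lemma.** *If $r$ is small, then $|F^{\rm reg}(t)|\le C_rh^2|t|^he^{\Lambda/2}/h!$ for $|t-t_1|\le2r$.*

**Proof.** Let $A=C(1+\Lambda)$. By (10), each $\hat f(s)$ is at most $Ae^{A|s|}$ on a fixed compact part of $\Omega_0$. The Borel transform of $\lambda^h(1-A\lambda)^{-Ch}$ at $|u|$ is at most $|u|^{h-1}e^{CA|u|}/(h-1)!$. Therefore
$$|\widehat{\partial_fF}(u)|\le\frac{|u|^{h-1}}{(h-1)!}\,e^{C(1+\Lambda)|u|}.\tag{13}$$
In the same way $|F^{\rm reg}(t)|\le C_rh^2|t|^he^{C\Lambda}/h!$ on $\Delta$. The constant in the exponent is independent of $r$. Indeed, only one factor in each term is evaluated outside the fixed compact set, and that factor is at most $C_r(1+\Lambda)e^{\Lambda/8}$.

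On the slit $(T-\rho_0,t_1]$, formulas (11), (12) and (13) give the same bound with $e^{\Lambda/4}$, since $\rho_0$ is small. Seen from the disc $|t-t_1|\le2r$, the harmonic measure of this slit in $\Delta$ tends to $1$ as $r\to0$. Apply the two constants theorem to $F^{\rm reg}(t)/t^h$. QED

From now on $r$ is fixed, and constants may depend on it. Let $\kappa>0$ be small. Call a skeleton with momenta *good* if
$$h\ge20N\quad\text{and}\quad\Lambda\le\kappa h .$$

The terms that are not good contribute a negligible sequence to $[W_n^{\rm reg}]_N$, uniformly on the tube. For $h<20N$, Lemma 5.2 and Proposition 3.1 give the bound $(2r)^{-N}(1+r/T)^{20N}e^{o(N)}$, and $(1+r/T)^{20}<2$. The terms with $\Lambda>\kappa h$ gain a factor $e^{-\kappa h/2}$, so their sum converges absolutely on a disc of radius larger than $r$.

For good terms $[F^{\rm reg}]_N=[\hat F]_N$, because the Volterra part vanishes to order $h$ at $t_1$.

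### Positivity

**5.3 Definition.** For $x=(x_e)$ put $x_\nu=\max_{e\ni\nu}x_e$, and
$$u_0(z)=\prod_\nu\Big(1+\frac{3x_\nu}{2z}\Big)^{-2/3}\prod_e\Big(1+\frac{3x_e}{2z}\Big)^{1/9},\qquad \Theta(x)=\frac{\sqrt h}{N!}\min_{3h/8\le z\le h/2}e^{zt_1}z^{N-h}u_0(z).$$

On this interval $e^{-C\Lambda}\le u_0\le1$. For $h\ge20N$ the interval contains $(h-N)/t_1$. So by Stirling's formula
$$c\,e^{-C\Lambda}\le\frac{(h-1)!\;\Theta(x)}{\binom hN t_1^{\,h-N}}\le C.\tag{14}$$
Since $\binom hNt_1^{h-N}\le\rho^{-N}(t_1+\rho)^h$, sets of measure at most $h!\,T^{-h}e^{-ch}$ contribute negligibly to $\sum_h\int\Theta\,|d\mu^p_{n,h}|$. This applies to the sets $\Lambda>\kappa h$.

**5.4 Lemma.** *Good terms satisfy $|[\hat F]_N|\le C\Theta(x)$. For real momenta they satisfy $[\hat F]_N\ge c\,\Theta(x)$. The constants are independent of $\kappa$.*

**Proof.** Take $\theta=0$. By Lemma 4.3, $F$ is realised on $\mathrm{Re}\,z\ge h/8$ by $z^{-h}u(z)$, where $\log u=\log u_0+O(1)$ and $\log u_0=O(\kappa h)$. For real momenta we may symmetrise each factor, so that $u$ is positive on the real axis. We have
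$$[\hat F]_N=\frac1{2\pi i\,N!}\int e^{zt_1}z^{N-h}u(z)\,dz .\tag{15}$$

Put $z=h\zeta$ and consider the phase $\varphi(\zeta)=t_1\zeta-(1-N/h)\log\zeta+h^{-1}\log u_0(h\zeta)$. Its last term is holomorphic, real on the real axis, and $O(\kappa)$. For small $\kappa$, $\varphi$ therefore has a unique minimum $\zeta_0$ on $[\frac38,\frac12]$, interior and uniformly non-degenerate. On the vertical line through $\zeta_0$, the real part of the last term varies by $O(\kappa\min(1,y^2))$. Hence
$$\mathrm{Re}\,\varphi(\zeta_0+iy)\le\varphi(\zeta_0)-c\log(1+y^2).$$
Integrating along this line gives the upper bound.

For real momenta, use $u$ in place of $u_0$ in the phase and apply Laplace's method. The minima for $u$ and $u_0$ differ by a bounded factor. QED

**5.5 Proposition.** *There are numbers $\omega_N\ge0$ with $\limsup\omega_N^{1/N}\ge1/r$ such that, up to negligible sequences,*

1. *$\sup_p e^{-3L(p)/2}\,|[W_4^{\rm reg}(p)]_N|\le C\omega_N$, the supremum being over the tube;*
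2. *$[W_n^{\rm reg}(p)]_N\ge c(n,p)\,\omega_N$ for all $n\ge4$ and all real $p$.*

**Proof.** Put $\bar x_e(\alpha)=\log_+\varsigma_e(\alpha)$. Summing over skeletons with four legs and $h\ge20N$ loops, define
$$\omega_N=\sum_G\frac1{|\mathrm{Aut}\,G|}\int\delta\Big(1-\sum\alpha_e\Big)\frac{\Theta(\bar x(\alpha))}{U_G(\alpha)^3}\,d\alpha .$$
Since $z\ge3h/8$ in Definition 5.3, any two vectors $x,\bar x$ satisfy
$$\Theta(x)\le\Theta(\bar x)\exp\Big(\frac8{3h}\sum_\nu(\bar x_\nu-x_\nu)_++\frac4{9h}\sum_e(x_e-\bar x_e)_+\Big).\tag{16}$$
In particular $\Theta(\bar x(s\alpha))/\Theta(\bar x(\alpha))$ is at most $\max(s^{-3/4},s^3)$, and it is at least $c$ for $1\le s\le2$.

(1) Take $q=\xi+I$ as in formula (1). If $e$ is the edge at $\nu$ with the largest $\varsigma_e$, then $(\bar x_\nu-x_\nu)_+\le\log_+(\varsigma_e/|\xi_e+I_e|)$. For every edge,
$$(x_e-\bar x_e)_+\le\log(1+|\xi_e|/\varsigma_e)+\log(1+|I_e|).$$
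Separate the two sums in (16) by Hölder's inequality with exponents $\frac{11}{10}$ and $11$. Then apply the inequality of arithmetic and geometric means to each sum.

The first sum requires a negative moment of a shifted Gaussian in $\mathbb R^6$, of order $\frac{11}{10}\cdot\frac{8k}{3h}<5.95$. This is bounded uniformly in the shift. The second sum gives $C(1+|p|)^{4E/(9h)}$, and $4E/(9h)<\frac32$. Thus
$$\mathbb E\,\Theta(x)\le Ce^{3L/2}\,\Theta(\bar x(\alpha)).$$
For four legs the radial part of $U_G^{-3}d\alpha$ is $ds$. Integrating over $s$ gives
$$\sum_{h\ge20N}\int\Theta\,|d\mu^p_{4,h}|\le Ce^{3L/2}\omega_N .\tag{17}$$
For complex $p$, replace the propagators by $(\frac34+|\mathrm{Re}\,q_e|^2)^{-1}$. Each $x_e$ changes by $O(1)$ on passing to real parts, and only the constants are affected. Now use Lemma 5.4.

(2) Attach $n-4$ further legs to the edges of a four-leg skeleton $G$ in all possible ways. The resulting graphs are skeletons. By Lemma 5.4 we may discard all other good terms. On good terms the boundedly many new factors in $u_0$ are $1+O(\kappa)$. So we may use the function $\Theta$ of $G$, evaluated on one segment of each edge. By (14) we may then drop the restriction $\Lambda\le\kappa h$.

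Subdivision changes neither $U_G$ nor $\xi$, and the positions of the new legs have total measure $(\sum\alpha_e)^{n-4}$. We have $\sum\alpha_e|I_e|^2\le C|p|^2\sum\alpha_e$ and $\mathbb E|x_e-\bar x_e|\le C(p)$. So (16) and Jensen's inequality give $\mathbb E\,\Theta(x)\ge c(p)\Theta(\bar x(\alpha))$. Restricting to $1\le\sum\alpha_e\le2$ proves (2).

Finally, Propositions 3.1 and 3.2 give a sequence of $h$ along which $\{\Lambda\le\kappa h\}$ has $\mu^0_{4,h}$-measure $h!\,T^{-h}e^{o(h)}$. For $N=\lfloor rh/T\rfloor$ we have $\binom hNt_1^{h-N}r^N=T^he^{o(h)}$. So (14) and (17) give $\omega_N\ge r^{-N}e^{-C\kappa h-o(h)}$. The numbers $\omega_N$ do not depend on $\kappa$, and we may let $\kappa\to0$. QED

### The Volterra parts

Choose $\rho\in(r,2r)$ so close to $r$ that the finitely many negligible sequences under consideration are $O(\rho^{-N})$. Put $\bar\omega_N=\max_{j\le N}\rho^j\omega_j$. This sequence tends to infinity. So $\bar\omega_N=\rho^N\omega_N$ for infinitely many $N$, which we call *records*.

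With $b=B-\frac32\lambda^2$, equations (3)–(5) read
$$\begin{gathered}b=\lambda(2\gamma-3\eta)-\tfrac32\lambda^2,\qquad\gamma=2S(0)-\eta S(0),\qquad\eta=-2v'+\eta v',\\(D+\tfrac32\lambda^2\partial_\lambda)v=2S^\circ-\eta S^\circ-\gamma v-b\,\partial_\lambda v,\\(D-2+\tfrac32\lambda^2\partial_\lambda)\Sigma=2v^\bullet-\eta v^\bullet-\eta\Sigma-b\,\partial_\lambda\Sigma .\end{gathered}\tag{18}$$

**5.6 Lemma.** *Let $f$ be $\hat W_n(p)-W_n^{\rm reg}(p)$, or the Borel transform of a product of two series on the right-hand sides of (18). Then $\rho^N[f]_N=o(\bar\omega_N)$, locally uniformly in the momenta.*

**Proof.** View $X=(S,b,\gamma,v,\eta,\Sigma)$ as taking values in a Banach space. Use the supremum norm on the tube, with weight $e^{-3L/2}$ for $S,v$ and weight $e^{-7L/2}$ for $\Sigma$. Put $|f|_N=\max_{j\le N}\rho^j\|[f]_j\|$.

Let $J(t,s)$ be a bounded holomorphic family of operators on $\Delta\times\Delta$. Expanding it on the bidisc of radius $2\rho$ around $(t_1,t_1)$ gives
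$$\rho^N\Big\|\Big[\int_{t_1}^tJ(t,s)\hat X(s)\,ds\Big]_N\Big\|\le C|\hat X|_N\sum_{i+j<N}\frac{2^{-i-j}}{N-i}\le\frac CN|\hat X|_N .\tag{19}$$

The Volterra part of $W_n$ has this form. Indeed, by (13) its kernel is bounded by
$$C\sum_h\frac{h\,(2\rho_0)^{h-1}}{(h-1)!}\int e^{7\Lambda/4}\,|d\mu^p_{n,h}|<\infty .$$

In each product in (18) one factor is independent of the momenta. So by (10) the regular part is bounded on $\Delta$, and the Volterra part has the form (19). For $b\,\partial_\lambda v$, apply this to $b\cdot\lambda^2\partial_\lambda v$ and differentiate twice in $t$. As $\hat b=O(t^2)$, the only extra term is $v_1\hat b(t)$, and $b$ is itself a sum of products. The term $b\,\partial_\lambda\Sigma$ is treated in the same way.

The operators on the left of (18) have the inverses $f\mapsto\int_0^\infty e^{(j-3t/2)\ell}f(e^{-\ell}p)\,d\ell$, with $j=0$ and $j=2$. These are bounded and holomorphic on $\Delta$, so they increase $|\cdot|_N$ by at most a constant factor. The linear terms are triangular in the order $S,b,\gamma,v,\eta,\Sigma$. Hence
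$$|\hat X|_N\le C+C|S^{\rm reg}|_N+C\max_{1\le j\le N}|\hat X|_j/j .$$
The last term is at most $C'+\frac12|\hat X|_N$. Proposition 5.5(1) now gives $|\hat X|_N\le C\bar\omega_N$. Apply (19) once more. QED

## 6 The singularity

### Green functions

**6.1 Theorem.** *For every $n\ge4$ and all real momenta $p$, the Borel transform of $W_n(p)=-g^{2-n}\Gamma^{(n)}(p)$ continues holomorphically along $[0,\frac{12}5)$ and is singular at $\frac{12}5$.*

**Proof.** The continuation is Theorem 4.5. By Proposition 5.5(2) and Lemma 5.6,
$$\rho^N[\hat W_n(p)]_N\ge(c-o(1))\,\bar\omega_N\longrightarrow\infty$$
along the records. So the Taylor series at $T-r$ has radius of convergence less than $2r$, for every small $r$. This excludes a continuation to a neighbourhood of $T$. QED

### The $\beta$-function

The vertex and the wave function enter $B$ with opposite signs, so here we need to compare their sizes.

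**6.2 Theorem.** *The Borel transform of the $\beta$-function $B$ continues holomorphically along $[0,\frac{12}5)$ and is singular at $\frac{12}5$.*

**Proof.** Write $s_N(p)=[S^{\rm reg}(p,-p,0)]_N$, and let $s_N'$ be its coefficient of $p^2$. We claim that, up to a negligible sequence,
$$s_N'\ge-s_N(0).\tag{20}$$

Grant this. By (18) and Lemma 5.6, up to terms whose coefficients are $o(\rho^{-N}\bar\omega_N)$,
$$\widehat{B/\lambda}=4\hat S(0)+6\hat v',\qquad(2+\tfrac32t)\,\hat v'=2\hat S'.$$
Up to such terms, the $N$-th coefficient of $(2+\frac32t)\widehat{B/\lambda}$ is therefore
$$(8+6t_1)s_N(0)+6s_{N-1}(0)+12s_N'\ \ge\ 10\,s_N(0)\ \ge\ c\,\omega_N .$$
We conclude as in Theorem 6.1.

It remains to prove (20). For $\mathrm{Re}\,z\ge h/8$ and $L\le2\kappa h$, Lemma 4.3 gives $v,\Pi=O(\kappa)$. So their $z$-derivatives are $O(\kappa/h)$ for $\mathrm{Re}\,z\ge h/4$. There, (3), (5) and (8) give
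$$Dv=-\frac1z+O\Big(\frac{\kappa+e^{-L/2}}h\Big),\qquad D\Pi=\frac1{6z}+O\Big(\frac{\kappa+e^{-L/2}}h\Big).$$
Write $f(p)=\int_0^\infty(Df)(e^{-\ell}p)\,d\ell$ for $f=v,\Pi$, and apply Cauchy's estimate to $Df$. This shows that at real momenta the gradients of $v$ and $\Pi$ are $O((\kappa+e^{-L/2})/h)$.

Consider real momenta $q$ with
$$\Lambda\le\kappa h/2,\qquad\sum_ee^{-2x_e}\le\kappa h.\tag{21}$$
The other momenta contribute negligibly to $s_N(0)$. For the second condition this follows from the remark after (14) and Markov's inequality, because scaling gives
$$\int\prod_e\frac{1+q_e^2}{\frac12+q_e^2}\,d\mu^0_{4,h}=2\int d\mu^0_{4,h}.$$
Under (21) we have $h^{-1}\sum_ee^{-x_e/2}=O(\kappa^{1/4})$. Let $1\le s\le2$ and $|I_e|\le1$. Replacing $q$ by $sq+I$ then multiplies the function $u(z)$ in (15) by
$$s^{-(k-E/6)/z}\big(1+O(\kappa^{1/4})\big).$$
Now $k-E/6=\frac32h+O(1)$, and the saddle point lies at $z\ge3h/8$. By Laplace's method, $[\hat F]_N$ is multiplied by at least $s^{-4}-C\kappa^{1/4}$.

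Let $p$ be real and small. A bridgeless graph has two edge-disjoint paths between its first two legs, so $\sum\alpha_e|I_e|^2\le\frac14p^2\sum\alpha_e$. Put $s^2=1+p^2/4$. Insert this bound in formula (1) for the good terms of $s_N(p)$, which are positive, and replace $\alpha$ by $\alpha/s^2$. This produces a factor $s^{-2}$ and replaces $\xi$ by $s\xi$. Hence, up to a negligible sequence,
$$s_N(p)\ge(s^{-6}-C\kappa^{1/4})\,s_N(0)\ge\big(1-\tfrac34p^2-C\kappa^{1/4}\big)s_N(0).$$
By Proposition 5.5 and Cauchy's estimate, $s_N(p)=s_N(0)+s_N'p^2+O(|p|^4s_N(0))$, again up to a negligible sequence. The constant is independent of $\kappa$. Choose first $p$ and then $\kappa$ small. This proves (20). QED

**6.3 Corollary.**

1. *The coefficients $f_h$ of $B$, and of each $W_n(p)$ with $n\ge4$ and $p$ real, satisfy*
$$\tfrac5{12}\le\limsup_h|f_h/h!|^{1/h}<\infty .$$
*These series diverge for every complex $g\ne0$, and they are not Borel summable for real $g$.*
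2. *In no renormalisation scheme do the four series $\Gamma^{(2)}(0)$, $\partial_{p^2}\Gamma^{(2)}(0)$, $\Gamma^{(3)}(0)$, $\Gamma^{(4)}(0)$ all converge.*

**Proof.** Part (1) follows from Theorems 4.5, 6.1 and 6.2. For (2), a change of scheme is a formal change of the coupling, the mass and the normalisation of the field. In any scheme, at zero momenta,
$$\lambda=\frac{(\Gamma^{(3)})^2}{(4\pi)^3(\partial_{p^2}\Gamma^{(2)})^3},\qquad W_4(0)=-\frac{\Gamma^{(2)}\Gamma^{(4)}}{(\Gamma^{(3)})^2}.$$
The convergent formal diffeomorphisms of the line form a group. So if all four series converged, $W_4(0)$ would be a convergent series in $\lambda$. QED

**6.4 Remark.** The proof locates the singularity but does not give its local form. It does not decide whether $\Gamma^{(2)}$ and $\Gamma^{(3)}$ at a fixed momentum are singular at $T$. The first ultraviolet renormalon is expected at $t=-\frac43$, closer to the origin than the instanton. Its existence is neither used nor proved here. If it exists, the first inequality in Corollary 6.3 is strict.
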